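\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{booktabs}
\usepackage[authoryear,round]{natbib}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{condition}{Condition}
\newtheorem{conjecture}{Conjecture}

\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\sgn}{sgn}

\title{Exact Coloring of the Intersection of Two Matroids\\ with Unequal Chromatic Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The chromatic number $\chi(M)$ of a matroid $M$ is the least number of independent sets that partition its ground set. Aharoni and Berger conjectured that a second matroid $N$ with a smaller chromatic number costs nothing: the ground set can still be partitioned into $\chi(M)$ sets, each independent in both matroids. The known general bound is $\chi(M)+\chi(N)$.
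We prove the conjectured equality for arbitrary matroids whenever the interval $[2\chi(N),\chi(M)]$ contains a prime, and hence whenever $\chi(M)\geq(2+o(1))\chi(N)$. For each value of $\chi(N)$, this settles the conjecture for all but finitely many values of $\chi(M)$, with no restriction on rank, size, or representability. When $N$ is a gammoid, for example a partition matroid, a prime in $(\chi(N),\chi(M)]$ is enough. For gammoids we also obtain the conjectured bound $k+1$ when $\chi(M)=\chi(N)=k$ and $k+1$ is prime. The proof compares a dimension bound, obtained by replacing color classes with their closures, with a determinantal cycle in characteristic $p$. Applications include exact decompositions into rainbow bases and rainbow spanning trees.
\end{abstract}

\section{Introduction}

\subsection{Partitions under two independence constraints}

Many decomposition problems ask for a partition of a finite set into few classes, each satisfying two constraints. In an edge coloring of a bipartite graph, each class meets every vertex on either side at most once. In a decomposition of an edge-labeled graph into rainbow forests, each class contains no cycle and repeats no label. In Rota's basis conjecture, each class is independent and takes one element from each of several given bases. In all three cases, the classes are common independent sets of two matroids $M$ and $N$. We write $\chi(M\cap N)$ for the least number of classes.

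For a single matroid, the least number of classes $\chi(M)$ is given by the formula of \citet{edmonds1965}. For two matroids, $\max\{\chi(M),\chi(N)\}$ is an obvious lower bound. Aharoni and Berger conjectured that this bound is attained whenever $\chi(M)\neq\chi(N)$, and that one more class suffices otherwise \citep{ab2006,abz2012,bs2024}.

\subsection{Challenges of exact coloring}

When the two chromatic numbers are equal, the lower bound need not be attained, and deciding whether it is attained is computationally intractable \citep{bs2021}. A proof of equality therefore has to use the slack in the less restrictive matroid $N$.

The difficulty is that $M$ may have no slack at all. If its ground set is a disjoint union of $\chi(M)$ bases, then every class must be a basis. Removing one common independent set at a time can leave a remainder that no longer splits into bases, and an approximate coloring leaves elements for which no extra class is available. Nor can $N$ be replaced by a more restrictive partition matroid at the price of a constant factor in its chromatic number \citep{akko2023}.

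\subsection{Our contribution}

We give a topological method that colors all elements at once and loses nothing on the side of $M$.

First, for arbitrary matroids $M$ and $N$, we prove that
\begin{equation}\label{eq:main}
\chi(M\cap N)\leq\max\{\chi(M),\,p\}
\end{equation}
for every odd prime $p\geq2\chi(N)$. Thus $\chi(M\cap N)=\chi(M)$ once $\chi(M)\geq(2+o(1))\chi(N)$. To our knowledge, no lower bound on $\chi(M)$ in terms of $\chi(N)$ was previously known to imply this equality, even for $\chi(N)=2$.

Second, when $N$ is a gammoid and $M$ is still arbitrary, we prove \eqref{eq:main} for every odd prime $p>\chi(N)$. The strict inequality is necessary. If $\chi(N)+1$ is prime, this gives the conjectured bound for every $M$ with $\chi(M)\geq\chi(N)$, including the case of equal chromatic numbers.

We do not prove the whole conjecture. For general matroids, the values of $\chi(M)$ from $\chi(N)$ up to about $2\chi(N)$ remain open.

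Section~\ref{sec:background} describes earlier work and states the conjecture and our two conditions on $N$. Section~\ref{sec:complex} presents the two topological lemmas, and Section~\ref{sec:main} derives the coloring theorems from them. Section~\ref{sec:applications} gives applications, and Section~\ref{sec:discussion} describes the limits of the method. Complete proofs appear in the Supplementary Materials.

\section{Background and problem set-up}\label{sec:background}

\subsection{Literature review}

Earlier results are mainly of two kinds. The first consists of bounds for all pairs of matroids. \citet{ab2006} proved $\chi(M\cap N)\leq2\max\{\chi(M),\chi(N)\}$, and \citet{bg2025} improved this to $\chi(M)+\chi(N)$. \citet{abz2012} verified the conjecture when both chromatic numbers equal two. The second consists of exact results that restrict both matroids. The lower bound is attained when both are strongly base orderable \citep{dm1976}, and for the classes studied by \citet{kz2005} and \citet{ty2019}. Closest to our setting, \citet{hkk2024} considered an arbitrary matroid that splits into $q\geq3$ bases, together with a partition matroid whose parts have at most two elements. They covered the ground set by a number of rainbow bases that is linear in $q$.

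Our tools come from Tverberg theory. The fact that joins of $(p-1)\times p$ chessboard complexes carry a nonzero obstruction modulo a prime $p$ is due to \citet{bmz2015}, and we use the degree form of this argument given by \citet{vz2011}. Our cycle is built from the tensor construction of \citet{sarkaria1992}. Bounding an equivariant index by the height of a poset is a standard device \citep{matousek2003}. Tverberg-type theorems involving matroids, with different conclusions, were proved by \citet{bkm2017} and \citet{patak2017}; the latter also compares closures of disjoint rainbow sets. Finally, our passage from partition matroids to arbitrary matroids adapts a reduction of \citet{hkl2011}.

\subsection{Notation and the Aharoni--Berger conjecture}

Throughout, $M$ and $N$ are loopless matroids on a set $E$ of $n\geq1$ elements. We write $r_M$ for the rank function of $M$, and $M|A$, $M/A$ and $M^*$ for restriction, contraction and dual. The \emph{density} of $M$ is
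\[
\gamma(M)=\max_{\emptyset\neq A\subseteq E}\frac{|A|}{r_M(A)}.
\]
The theorem of \citet{edmonds1965} states that $\chi(M)=\lceil\gamma(M)\rceil$. Classes of a partition may be empty.

A \emph{partition matroid} is given by a partition of $E$ into parts, and a set is independent if it meets each part at most once. A \emph{transversal matroid} is given by a bipartite graph, and a subset of one side is independent if it can be matched into the other side. \emph{Gammoids} are exactly the contractions of transversal matroids \citep{ip1973}. They include all partition, transversal and laminar matroids.

We use the formulation of the conjecture in \citet{bs2024}.

\begin{conjecture}[Aharoni and Berger]\label{conj}
\leavevmode
\begin{enumerate}
\item[(a)] If $\chi(M)>\chi(N)$, then $\chi(M\cap N)=\chi(M)$.
\item[(b)] If $\chi(M)=\chi(N)$, then $\chi(M\cap N)\leq\chi(M)+1$.
\end{enumerate}
\end{conjecture}

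\subsection{Conditions on the second matroid}

From now on, $p$ denotes an odd prime. We consider two conditions on $N$, either of which will imply \eqref{eq:main}.

\begin{condition}[Nonvanishing product of linear forms]\label{cond:forms}
There are a field $\F$ of characteristic $p$ and linear forms $\ell_e\in\F[t_1,\ldots,t_m]$, $e\in E$, such that
\begin{enumerate}
\item[(i)] $A\subseteq E$ is independent in $N$ whenever the family $(\ell_e)_{e\in A}$ is linearly independent;
\item[(ii)] $\prod_{e\in E}\ell_e$ does not belong to the ideal $(t_1^p,\ldots,t_m^p)$.
\end{enumerate}
\end{condition}

\noindent Part (ii) says that the product contains a monomial with all exponents at most $p-1$. It is the criterion of \citet{fedder1983} for $F$-purity, although we use nothing from that theory. A partition matroid with parts of size at most $p-1$ satisfies Condition~\ref{cond:forms}: take $\ell_e=t_i$ for every $e$ in the $i$th part. The same is true for gammoids.

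\begin{lemma}\label{lem:gammoid}
Every gammoid $N$ with $\chi(N)\leq p-1$ satisfies Condition~\ref{cond:forms}.
\end{lemma}

\noindent The proof is in Supplementary Material~\ref{proof:gammoid}. The second condition places no structural restriction on $N$.

\begin{condition}[Half density]\label{cond:half}
$2\gamma(N)\leq p$.
\end{condition}

\noindent Condition~\ref{cond:half} holds whenever $2\chi(N)\leq p$. Both conditions pass from $N$ to its restrictions. For Condition~\ref{cond:forms}, this is because a divisor of a polynomial outside an ideal is also outside that ideal.

\section{The complex of partial colorings}\label{sec:complex}

\subsection{Partial colorings and cyclic symmetry}

A \emph{free complex} is a finite simplicial complex with a simplicial action of $\Zp$ in which no nonidentity element maps a nonempty face to itself. Joins and invariant subcomplexes of free complexes are free. An \emph{equivariant map} is a continuous map between geometric realizations that commutes with the actions.

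A \emph{partial coloring} of $E$ is a family $(A_c)_{c\in\Zp}$ of pairwise disjoint subsets of $E$. We identify it with the set $\{(e,c):e\in A_c\}$. The partial colorings are then the faces of a simplicial complex $X(E)$ of dimension $n-1$ on the vertex set $E\times\Zp$. The shift $(e,c)\mapsto(e,c+1)$ makes $X(E)$ a free complex.

A partial coloring is \emph{$M$-proper} if it colors every element of $E$ and each class is independent in $M$. We consider two invariant subcomplexes of $X(E)$:
\begin{align*}
B(M)&=\{\text{partial colorings that are not $M$-proper}\},\\
K(N)&=\{\text{partial colorings whose classes are all independent in $N$}\}.
\end{align*}
The first is a complex because $M$-proper colorings are maximal faces of $X(E)$. By definition,
\begin{equation}\label{eq:inclusion}
\chi(M\cap N)>p\quad\Longleftrightarrow\quad K(N)\subseteq B(M).
\end{equation}

\subsection{A dimension bound from closures}

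\begin{lemma}\label{lem:closure}
If $\chi(M)\leq p$, then $B(M)$ admits an equivariant map to a free complex of dimension at most $n-2$.
\end{lemma}

\noindent The map replaces each color class by its closure. The ranks of these closures add up to at most $n-1$ unless the coloring is $M$-proper, which accounts for the lost dimension. The shift fixes a tuple of closures only when all $p$ classes span the same flat $F$, and this forces $|F|=p\,r_M(F)$. Splitting $M$ along such flats beforehand removes these fixed points. Supplementary Material~\ref{proof:closure} contains the proof.

\subsection{An obstruction from determinants}

\begin{lemma}\label{lem:cycle}
If $N$ satisfies Condition~\ref{cond:forms}, then $K(N)$ admits no equivariant map to a free complex of dimension at most $n-2$.
\end{lemma}

\noindent For a partition matroid, $K(N)$ is a join of chessboard complexes, and Lemma~\ref{lem:cycle} is the obstruction of \citet{bmz2015} and \citet{vz2011}. In general, we construct an invariant cycle whose coefficients are determinants. Its class in the homology of $\Zp$ is a nonzero multiple of a coefficient of $\prod_e\ell_e$. Supplementary Material~\ref{proof:cycle} gives a direct proof that includes the chessboard case.

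\section{Exact coloring theorems}\label{sec:main}

\subsection{An arbitrary matroid and a gammoid}

When $\chi(M)\leq p$ and Condition~\ref{cond:forms} holds, Lemmas~\ref{lem:closure} and~\ref{lem:cycle} rule out the inclusion in \eqref{eq:inclusion}. When $\chi(M)>p$, we start from an optimal coloring of $M$ and recolor $p$ classes at a time.

\begin{theorem}[Coloring under a nonvanishing product]\label{thm:forms}
If $N$ satisfies Condition~\ref{cond:forms}, then $\chi(M\cap N)\leq\max\{\chi(M),p\}$ for every matroid $M$. In particular, this holds if $N$ is a gammoid with $\chi(N)<p$.
\end{theorem}

\noindent The proof is in Supplementary Material~\ref{proof:forms}. The number of classes in the conclusion need not be prime.

\subsection{Two arbitrary matroids}

A set is independent in $N$ exactly when it is disjoint from some basis of $N^*$. We can therefore certify that a class is independent in $N$ by placing a basis of $N^*$ in the same class and forbidding an element to share a class with its own copy. This is a partition constraint. Under Condition~\ref{cond:half}, at most $p-2$ copies of each element are needed, so the parts have size at most $p-1$ and Theorem~\ref{thm:forms} applies.

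\begin{theorem}[Coloring two arbitrary matroids]\label{thm:general}
If $N$ satisfies Condition~\ref{cond:half}, then $\chi(M\cap N)\leq\max\{\chi(M),p\}$ for every matroid $M$.
\end{theorem}

\noindent The proof, in Supplementary Material~\ref{proof:general}, depends on Theorem~\ref{thm:forms} being exact. With even one extra class, the copies in a class would no longer have to form a basis of $N^*$.

\begin{corollary}\label{cor:conj}
Let $k=\chi(N)\geq2$.
\begin{enumerate}
\item[(i)] For arbitrary $M$ and $N$, Conjecture~\ref{conj}(a) holds if $[2k,\chi(M)]$ contains a prime. This is the case if $\chi(M)\geq4k-3$ and, for all sufficiently large $k$, if $\chi(M)\geq2k+2k^{0.525}$.
\item[(ii)] If $N$ is a gammoid, Conjecture~\ref{conj}(a) holds if $(k,\chi(M)]$ contains a prime. For all sufficiently large $k$, this is the case if $\chi(M)\geq k+2k^{0.525}$.
\item[(iii)] Conjecture~\ref{conj}(b) holds if $N$ is a gammoid and $k+1$ is prime, and also if $N$ is a partition matroid and $k$ is prime.
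\end{enumerate}
\end{corollary}

\noindent See Supplementary Material~\ref{proof:conj} for the proof and Table~\ref{tab} for small values of $k$. When $N$ is a partition matroid, part (iii) covers every $k\leq7$.

\begin{table}[ht]
\centering
\caption{Values of $\chi(M)$ from which $\chi(M\cap N)=\chi(M)$ is guaranteed for every matroid $M$.}
\label{tab}
\medskip
\begin{tabular}{lccccccccc}
\toprule
$\chi(N)$ & 2 & 3 & 4 & 5 & 6 & 7 & 8 & 9 & 10\\
\midrule
$N$ arbitrary & 5 & 7 & 11 & 11 & 13 & 17 & 17 & 19 & 23\\
$N$ a gammoid & 3 & 5 & 5 & 7 & 7 & 11 & 11 & 11 & 11\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Illustrative example}\label{sec:example}

The classical obstruction on $K_4$, with parallel edges added, shows that Theorem~\ref{thm:forms} is sharp. Fix $k\geq2$. Let $M$ be the cycle matroid of the multigraph on $\{1,2,3,4\}$ with one copy of each of $12,13,23$ and $k-1$ copies of each of $14,24,34$. Its $3k$ edges split into two spanning paths and $k-2$ stars, so $\chi(M)=k$. Let $N$ be the partition matroid whose three parts consist of the copies of the edges in the three perfect matchings of $K_4$. Each part has size $k$, so $\chi(N)=k$.

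A partition into $k$ common independent sets would consist of spanning trees with one edge from each part. Such a tree is a star, so it contains zero or two of the edges $12,13,23$. These three edges therefore cannot be distributed among the trees, and $\chi(M\cap N)\geq k+1$. With $k=p-1$, the bound in Theorem~\ref{thm:forms} is attained. With $k=p$, the example shows that $\chi(N)<p$ cannot be weakened to $\chi(N)\leq p$.

\section{Applications}\label{sec:applications}

\subsection{Rainbow bases and rainbow spanning trees}

Suppose that the elements of $E$ carry labels, and call a set \emph{rainbow} if its labels are distinct. If $E$ is a disjoint union of $q$ bases, then any partition into $q$ independent sets consists of bases. Theorem~\ref{thm:forms} therefore gives the following.

\begin{corollary}\label{cor:rainbow}
Suppose that $E$ is a disjoint union of $q\geq p$ bases of $M$ and that each label occurs at most $p-1$ times. Then $E$ is a disjoint union of $q$ rainbow bases.
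\end{corollary}

\noindent With $p=3$, this replaces the linear bound of \citet{hkk2024} by the optimal value $q$ for every $q\geq3$.

The complete graph $K_{2q}$ splits into $q$ spanning trees. By Corollary~\ref{cor:rainbow}, it splits into $q$ rainbow spanning trees whenever each label occurs fewer times than the largest prime not exceeding $q$, for $q\geq3$. This prime is $(1-o(1))q$, whereas no label can occur more than $q$ times in such a decomposition. The labeling need not be a proper edge coloring. The case of $1$-factorizations, in which every label occurs exactly $q$ times, was settled for large $q$ by \citet{gkmo2021} and is not covered here.

\subsection{The covering form of Rota's basis conjecture}

Let $B_1,\ldots,B_k$ be disjoint bases of a matroid of rank $k\geq2$. A \emph{transversal basis} is a basis with one element in each $B_i$. Because every $B_i$ spans, an independent set meeting each $B_i$ at most once extends to a transversal basis. Corollary~\ref{cor:conj}(iii) therefore covers $\bigcup_iB_i$ by $k+1$ transversal bases whenever $k$ or $k+1$ is prime. For every $k$, Theorem~\ref{thm:forms} gives a cover whose size is the least prime exceeding $k$, which is $k+O(k^{0.525})$. This recovers the asymptotic covering theorem of \citet{ms2025} with a polynomial error term.

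\section{Discussion}\label{sec:discussion}

We have shown that a second matroid constraint does not increase the chromatic number when it is less restrictive than the first by a factor of $2+o(1)$, or by a factor of $1+o(1)$ in the case of a gammoid. The two matroids play different roles. Lemma~\ref{lem:closure} uses only the necessary condition $\chi(M)\leq p$, and all of the slack is spent on $N$.

The method has three limitations. First, the factor two in Theorem~\ref{thm:general} comes from leaving one color unused on each element and its copies. It cannot be removed simply by extending Lemma~\ref{lem:gammoid} to all matroids that are representable in characteristic $p$. For the standard representation of the cycle matroid of $K_{p+1}$, whose density is $(p+1)/2$, the product of the forms is a Vandermonde determinant, and each of its monomials has an exponent equal to $p$.

Second, primality is used both to obtain a free action and to ensure that $(p-1)!$ is nonzero modulo $p$. This leaves a gap between $\chi(N)$ and the next prime even for gammoids. Our results also do not give part (a) of the conjecture when the gammoid has the larger chromatic number, except in the range of Theorem~\ref{thm:general}.

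Third, the proof establishes existence only. We do not know whether these optimal colorings can be found in polynomial time.

\newpage
\setcounter{section}{0}
\setcounter{equation}{0}
\renewcommand{\thesection}{S\arabic{section}}
\renewcommand{\theequation}{S\arabic{equation}}
\renewcommand{\theHsection}{S\arabic{section}}
\renewcommand{\theHequation}{S\arabic{equation}}

\begin{center}
{\Large\textbf{Supplementary Materials}}
\end{center}

\section{Proofs}

\subsection{Proof of Lemma~\ref{lem:gammoid}}\label{proof:gammoid}

Write $N=N_0/C$, where $N_0$ is the transversal matroid of a bipartite graph between $E\cup C$ and $\{1,\ldots,u\}$. After deleting the elements of $C$ outside a basis of $C$, we may assume that $C$ is independent in $N_0$. Then $A\subseteq E$ is independent in $N$ exactly when $A\cup C$ can be matched.

Introduce an indeterminate $y_{ai}$ for each edge $ai$, and let $\F$ be the field of rational functions in these indeterminates over $\F_p$. For $a\in E\cup C$, set $\lambda_a=\sum_i y_{ai}t_i$, where the sum runs over the neighbors of $a$. Expanding minors shows that a family of these forms is linearly independent exactly when its index set can be matched. Define
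\[
\Pi=\prod_{e\in E}\lambda_e\prod_{f\in C}\lambda_f^{\,p-1},
\qquad J=(t_1^p,\ldots,t_u^p).
\]

We first show that $\Pi\notin J$. By the multinomial theorem,
\[
\Pi=\sum_{\mu}\Bigg(\prod_{f\in C}\frac{(p-1)!}{\prod_i\mu_{fi}!}\Bigg)\prod_{ai}(y_{ai}t_i)^{\mu_{ai}},
\]
where $\mu$ ranges over the nonnegative integer edge weights with total weight $1$ at each $e\in E$ and $p-1$ at each $f\in C$. Every coefficient in parentheses is nonzero modulo $p$. Distinct $\mu$ give distinct monomials in the $y_{ai}$, so no terms cancel.

Partition $E$ into sets $I_1,\ldots,I_{p-1}$ that are independent in $N$, and choose a matching of each $I_j\cup C$. The sum of these $p-1$ matchings is one of the weights $\mu$, and its total weight at each $i\in\{1,\ldots,u\}$ is at most $p-1$. Hence $\Pi\notin J$.

In characteristic $p$, the ideal $J$ contains the $p$th power of every linear form, so it does not depend on the choice of linear coordinates. Extend $(\lambda_f)_{f\in C}$ to a basis of the linear forms by adding $s_1,\ldots,s_m$. Let $\ell_e$ be the component of $\lambda_e$ in the span of $s_1,\ldots,s_m$. Since $\lambda_f^p\in J$,
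\[
\Pi\equiv\prod_{e\in E}\ell_e\prod_{f\in C}\lambda_f^{\,p-1}\pmod J.
\]
Therefore $\prod_e\ell_e\notin(s_1^p,\ldots,s_m^p)$, which is part (ii) of Condition~\ref{cond:forms}. If $(\ell_e)_{e\in A}$ is linearly independent, then so is $(\lambda_a)_{a\in A\cup C}$. Thus $A\cup C$ can be matched, which gives part (i). \hfill$\square$

\subsection{Proof of Lemma~\ref{lem:closure}}\label{proof:closure}

Since $\chi(M)\leq p$, we have $|A|\leq p\,r_M(A)$ for all $A\subseteq E$.

\paragraph{Step 1: Splitting along tight sets.}
We claim that there are a partition of $E$ into nonempty sets $E_1,\ldots,E_s$ and matroids $M_j$ on $E_j$, with rank functions $r_j$, such that
\begin{enumerate}
\item[(P1)] if $I_j$ is independent in $M_j$ for each $j$, then $\bigcup_jI_j$ is independent in $M$;
\item[(P2)] $|A|\leq p\,r_j(A)$ for every $A\subseteq E_j$, and equality is possible only for $A=\emptyset$ or $A=E_j$.
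\end{enumerate}
We use induction on $|E|$. If no nonempty proper subset $A$ satisfies $|A|=p\,r_M(A)$, take $s=1$ and $M_1=M$. Otherwise fix such a set $A$. The restriction $M|A$ satisfies the same density inequalities as $M$. So does $M/A$, because for $D\subseteq E\setminus A$,
\[
|D|=|A\cup D|-|A|\leq p\{r_M(A\cup D)-r_M(A)\}=p\,r_{M/A}(D).
\]
Apply the induction hypothesis to $M|A$ and $M/A$. The union of an independent set of $M|A$ and an independent set of $M/A$ is independent in $M$, so the claim follows. By (P2), each $M_j$ is loopless. Put $n_j=|E_j|$.

\paragraph{Step 2: Closures in one piece.}
Fix $j$, and let $\cl$ denote closure in $M_j$. Let $\sigma=(A_c)_{c\in\Zp}$ be a nonempty partial coloring of $E_j$ that is not $M_j$-proper. Then
\begin{equation}\label{eq:height}
1\leq\sum_c r_j(A_c)\leq n_j-1.
\end{equation}
The lower bound holds because $M_j$ is loopless. For the upper bound, $\sum_cr_j(A_c)\leq\sum_c|A_c|\leq n_j$, and equality throughout would make $\sigma$ proper.

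Moreover, the flats $\cl(A_c)$ are not all equal. Suppose that they all equal $F$. Then $F\neq\emptyset$ and, by (P2),
\[
|F|\geq\sum_c|A_c|\geq\sum_cr_j(A_c)=p\,r_j(F)\geq|F|.
\]
All of these inequalities are equalities. The last one gives $F=E_j$, the first shows that every element of $E_j$ is colored, and the second shows that every class is independent. This contradicts the choice of $\sigma$.

\paragraph{Step 3: A free poset for each piece.}
Let $Q_j^-$ be the set of nonconstant tuples $(F_c)_{c\in\Zp}$ of flats of $M_j$ with $1\leq\sum_cr_j(F_c)\leq n_j-1$, ordered by componentwise inclusion. Call $\sum_cr_j(F_c)$ the height of the tuple. Form $Q_j$ by adding the $M_j$-proper colorings as pairwise incomparable elements of height $n_j$, each lying above all of $Q_j^-$.

Height increases strictly along chains. Hence chains in $Q_j$ have at most $n_j$ elements, and chains in $Q_j^-$ have at most $n_j-1$.

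The group $\Zp$ acts on $Q_j$ by shifting colors, preserving order and height. Since $p$ is prime, no nonidentity element fixes a nonconstant tuple or a nonempty coloring. A chain that is mapped to itself is fixed elementwise, because its elements have distinct heights. The order complex $Y_j$ of $Q_j$, whose faces are the chains, is therefore a free complex.

For a nonempty face $\sigma=(A_c)$ of $X(E_j)$, define
\[
f_j(\sigma)=
\begin{cases}
\sigma & \text{if $\sigma$ is $M_j$-proper},\\
(\cl(A_c))_{c\in\Zp} & \text{otherwise}.
\end{cases}
\]
By Step 2, $f_j$ takes values in $Q_j$. It commutes with the shift. It also preserves order, since closure is monotone and proper colorings are maximal faces. It thus induces a simplicial map from the barycentric subdivision of $X(E_j)$ to $Y_j$, and hence an equivariant map $X(E_j)\to Y_j$. A face that is not $M_j$-proper is sent into the order complex of $Q_j^-$.

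\paragraph{Step 4: Joining the pieces.}
Since $X(E)=X(E_1)*\cdots*X(E_s)$, the join of these maps is an equivariant map from $X(E)$ to the free complex $Y=Y_1*\cdots*Y_s$. Let $\sigma$ be a face of $B(M)$. By (P1), its restriction to some $E_j$ is not $M_j$-proper; this restriction may be empty. The image of $\sigma$ is then contained in faces of $Y$ with at most
\[
(n_j-1)+\sum_{i\neq j}n_i=n-1
\]
vertices. Thus $B(M)$ is mapped into the $(n-2)$-skeleton of $Y$. \hfill$\square$

\subsection{Proof of Lemma~\ref{lem:cycle}}\label{proof:cycle}

All chains have coefficients in the field $\F$ of Condition~\ref{cond:forms}.

\paragraph{Step 1: The index of an invariant cycle.}
We recall a standard construction. Let $Y$ be a free complex and let $g$ generate $\Zp$. The chain groups of $Y$ are free $\F[\Zp]$-modules. The operator $1+g+\cdots+g^{p-1}$ therefore identifies the cellular chain complex of $Y/\Zp$ with the complex of invariant chains of $Y$. In this way an invariant $d$-cycle $z$, where $d\geq1$, determines a class in $H_d(Y/\Zp;\F)$. Let
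\[
\iota(z)\in H_d(\mathrm{B}\Zp;\F)\cong\F
\]
be its image under the map to the classifying space. The following properties hold.
\begin{enumerate}
\item[(I1)] The index $\iota$ is linear, and $\iota(h_*z)=\iota(z)$ for every equivariant simplicial map $h$ between free complexes.
\item[(I2)] If $z$ is supported on an invariant subcomplex that admits an equivariant map to a free complex $Y'$ of dimension less than $d$, then $\iota(z)=0$.
\item[(I3)] If $Y$ is a $d$-sphere and $z\neq0$, then $\iota(z)\neq0$.
\end{enumerate}
Property (I1) follows from the naturality of classifying maps. For (I2), the classifying map of the subcomplex factors up to homotopy through $Y'/\Zp$, whose $d$th homology vanishes. For (I3), the sphere is $(d-1)$-connected, so a classifying space can be obtained from $Y/\Zp$ by attaching cells of dimension greater than $d$. Hence $H_d(Y/\Zp;\F)\to H_d(\mathrm{B}\Zp;\F)$ is onto, and some invariant $d$-cycle has nonzero index. The $d$-cycles of the sphere form a one-dimensional space, which proves (I3).

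\paragraph{Step 2: Padding the ground set.}
By Condition~\ref{cond:forms}(ii), some monomial $t_1^{a_1}\cdots t_m^{a_m}$ with all $a_i\leq p-1$ has a coefficient $H\neq0$ in $\prod_{e\in E}\ell_e$. For each $i$, add $p-1-a_i$ new elements and assign them the form $t_i$. Let $E_0$ be the set of new elements, and put $E^+=E\cup E_0$. Since $\sum_ia_i=n$, we have $|E^+|=m(p-1)$. Put $d=m(p-1)-1\geq1$.

Write $\ell_e=\sum_iv_{ei}t_i$ for $e\in E^+$. Call a map $\varphi:E^+\to\{1,\ldots,m\}$ \emph{balanced} if each of its fibers has $p-1$ elements. The coefficient of $(t_1\cdots t_m)^{p-1}$ in $\prod_{e\in E^+}\ell_e$ is $H$, so
\begin{equation}\label{eq:H}
\sum_{\varphi\text{ balanced}}\ \prod_{e\in E^+}v_{e,\varphi(e)}=H\neq0.
\end{equation}

\paragraph{Step 3: The determinantal cycle.}
Let $W=\F^{\Zp}/\langle(1,\ldots,1)\rangle$, and let $w_c\in W$ be the image of the $c$th standard basis vector. Then $\sum_cw_c=0$, and the vectors $w_c$ with $c\neq0$ form a basis of $W$. Let $L$ be the space of linear forms in $t_1,\ldots,t_m$. Fix an order on $E^+$ and an order on the basis $\{t_i\otimes w_c:c\neq0\}$ of $L\otimes W$.

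For $x\in\Zp^{E^+}$, let $[x]$ be the oriented $d$-simplex of $X(E^+)$ with vertices $(e,x_e)$, listed in the order of $E^+$. Define
\begin{equation}\label{eq:z}
z=\sum_{x}\det\big(\ell_e\otimes w_{x_e}\big)_{e\in E^+}\,[x].
\end{equation}
Each determinant has $m(p-1)$ columns in a space of dimension $m(p-1)$. The chain $z$ has three properties.

First, $z$ is a cycle. The coefficient in $\partial z$ of a face that omits $e$ is, up to sign, the sum of the determinants over the $p$ values of $x_e$. This sum vanishes because $\sum_cw_c=0$.

Second, $z$ is invariant. The shift $w_c\mapsto w_{c+1}$ induces a linear map of $L\otimes W$ whose $p$th power is the identity. Its determinant is a $p$th root of unity in characteristic $p$, and so equals $1$.

Third, $z$ is supported on $K(N)*X(E_0)$. If the determinant at $x$ is nonzero, then for each $c$ the columns $\ell_e\otimes w_c$ with $x_e=c$ are linearly independent, and hence so are the corresponding forms $\ell_e$. By Condition~\ref{cond:forms}(i), the set $\{e\in E:x_e=c\}$ is independent in $N$.

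\paragraph{Step 4: Computing the index.}
For $\varphi:E^+\to\{1,\ldots,m\}$, let $z_\varphi$ be the invariant cycle of $X(E^+)$ obtained from \eqref{eq:z} by replacing $\ell_e$ with $t_{\varphi(e)}$. If $\varphi$ is not balanced, then at least $p$ columns lie in one space $t_i\otimes W$ of dimension $p-1$, and $z_\varphi=0$. By multilinearity,
\begin{equation}\label{eq:expand}
z=\sum_{\varphi\text{ balanced}}\Bigg(\prod_{e\in E^+}v_{e,\varphi(e)}\Bigg)z_\varphi.
\end{equation}

A permutation $\pi$ of $E^+$ acts on $X(E^+)$ by the equivariant automorphism $(e,c)\mapsto(\pi(e),c)$, and $\pi_*[x]=\sgn(\pi)[x\circ\pi^{-1}]$. Permuting the columns of the determinant produces the same sign, so $\pi_*z_\varphi=z_{\varphi\circ\pi^{-1}}$. Any two balanced maps differ by such a permutation. By (I1), the index $\iota(z_\varphi)$ has a common value $\kappa$ for all balanced $\varphi$.

To see that $\kappa\neq0$, let $S$ be the join of $m$ copies of the boundary of the simplex with vertex set $\Zp$. This is a $d$-sphere with vertices $(i,c)$. It is a free complex, because no nonempty proper subset of $\Zp$ is invariant under a nontrivial shift. For balanced $\varphi$, each fiber uses at most $p-1$ colors in any partial coloring. Hence $h(e,c)=(\varphi(e),c)$ defines an equivariant simplicial map $h:X(E^+)\to S$.

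Consider the facet $\tau=\{(i,c):c\neq0\}$ of $S$, oriented by the chosen order of the basis of $L\otimes W$. The simplex $[x]$ maps onto $\tau$ exactly when $x$ is a bijection from each fiber of $\varphi$ to $\Zp\setminus\{0\}$. There are $((p-1)!)^m$ such $x$. For each of them, $h_*[x]=\varepsilon\tau$ and $\det(t_{\varphi(e)}\otimes w_{x_e})=\varepsilon$ with the same sign $\varepsilon$. The coefficient of $\tau$ in $h_*z_\varphi$ is therefore $((p-1)!)^m$, which is nonzero in $\F$. By (I1) and (I3), $\kappa\neq0$.

Equations \eqref{eq:H} and \eqref{eq:expand} now give $\iota(z)=\kappa H\neq0$.

\paragraph{Step 5: Conclusion.}
Suppose that $K(N)$ admits an equivariant map to a free complex $Y$ of dimension at most $n-2$. Joining with the identity gives an equivariant map from $K(N)*X(E_0)$ to the free complex $Y*X(E_0)$, whose dimension is at most $n-2+|E_0|=d-1$. By Step 3 and (I2), $\iota(z)=0$. This contradicts Step 4. \hfill$\square$

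\subsection{Proof of Theorem~\ref{thm:forms}}\label{proof:forms}

\paragraph{Step 1: The case $\chi(M)\leq p$.}
If $\chi(M\cap N)>p$, then $K(N)\subseteq B(M)$ by \eqref{eq:inclusion}. Restricting the map of Lemma~\ref{lem:closure} to $K(N)$ contradicts Lemma~\ref{lem:cycle}. Hence $\chi(M\cap N)\leq p$.

\paragraph{Step 2: The case $\chi(M)>p$.}
Among the partitions of $E$ into $\chi(M)$ sets that are independent in $M$, choose one with the fewest classes that are dependent in $N$. Suppose that some class is dependent in $N$, and let $U$ be its union with any $p-1$ other classes. Then $\chi(M|U)\leq p$, and $N|U$ satisfies Condition~\ref{cond:forms}. By Step 1, $U$ can be partitioned into $p$ common independent sets. Using them in place of the original $p$ classes reduces the number of dependent classes, a contradiction.

The statement about gammoids follows from Lemma~\ref{lem:gammoid}. \hfill$\square$

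\subsection{Proof of Theorem~\ref{thm:general}}\label{proof:general}

Condition~\ref{cond:half} passes to restrictions. By the recoloring argument in Step 2 of Supplementary Material~\ref{proof:forms}, it suffices to treat the case $\chi(M)\leq p$. Let $\rho=n-r_N(E)$ be the rank of $N^*$.

\paragraph{Step 1: Choosing bases of the dual.}
Replace each element of $N$ by two parallel copies. The resulting matroid has density $2\gamma(N)\leq p$, so Edmonds' theorem partitions it into $p$ independent sets. The two copies of an element lie in different sets. Projecting to $E$ and extending, we obtain bases $B_1,\ldots,B_p$ of $N$ such that each element belongs to at least two of them. Their complements $D_j=E\setminus B_j$ are bases of $N^*$, and each element belongs to at most $p-2$ of the $D_j$.

\paragraph{Step 2: An auxiliary pair of matroids.}
Let $E'=\{(e,j):1\leq j\leq p,\ e\in D_j\}$, regarded as disjoint from $E$. Define a matroid $M'$ on $E'$ by declaring a set independent if its projection to $E$ is injective and has an image that is independent in $N^*$. The sets $D_j\times\{j\}$ partition $E'$ into $p$ bases of $M'$. Hence $M'$ is loopless and has rank $\rho$, and $|E'|=p\rho$. The direct sum $M\oplus M'$ satisfies $\chi(M\oplus M')\leq p$.

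Let $P$ be the partition matroid on $E\cup E'$ with parts
\[
\{e\}\cup\{(e,j):e\in D_j\},\qquad e\in E.
\]
By Step 1, each part has at most $p-1$ elements, so $P$ satisfies Condition~\ref{cond:forms}.

\paragraph{Step 3: Reading off the coloring.}
By Theorem~\ref{thm:forms}, $E\cup E'$ has a partition into $p$ sets that are independent in both $M\oplus M'$ and $P$. Write these sets as $A_c\cup A'_c$, with $A_c\subseteq E$ and $A'_c\subseteq E'$. The sets $A_c$ partition $E$ and are independent in $M$.

Each $A'_c$ has at most $\rho$ elements, and their sizes add up to $p\rho$. Every $A'_c$ therefore has exactly $\rho$ elements, and its projection $D'_c$ is a basis of $N^*$. Independence in $P$ gives $A_c\cap D'_c=\emptyset$. Thus $A_c$ is contained in $E\setminus D'_c$, which is a basis of $N$. Each $A_c$ is therefore independent in both $M$ and $N$. \hfill$\square$

\subsection{Proof of Corollary~\ref{cor:conj}}\label{proof:conj}

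Since $k\geq2$, every prime in either interval is odd. The first assertions of (i) and (ii) follow from Theorems~\ref{thm:general} and~\ref{thm:forms}, respectively, together with $\chi(M\cap N)\geq\chi(M)$.

By Bertrand's postulate, for every integer $x\geq4$ there is a prime strictly between $x$ and $2x-2$. Taking $x=2k$ gives the bound $4k-3$. \citet{bhp2001} proved that $[x-x^{0.525},x]$ contains a prime for all sufficiently large $x$. Taking $x=2k+2k^{0.525}$ and $x=k+2k^{0.525}$ gives the two remaining bounds, since for large $k$ the left endpoints exceed $2k$ and $k$, respectively.

For (iii), let $\chi(M)=\chi(N)=k$. If $N$ is a gammoid and $k+1$ is prime, apply Theorem~\ref{thm:forms} with $p=k+1$. This includes $k=2$.

It remains to treat a partition matroid $N$ when $k$ is an odd prime. The union of any $j$ parts of size $k$ has $jk$ elements, so its rank in $M$ is at least $j$. By the theorem of \citet{rado1942}, a family of sets has an independent transversal whenever the union of any $j$ of them has rank at least $j$. Hence there is a set $T$, independent in $M$, that consists of one element from each part of size $k$. This set is also independent in $N$. All parts of $N|(E\setminus T)$ have size at most $k-1$, so Theorem~\ref{thm:forms} with $p=k$ partitions $E\setminus T$ into $k$ common independent sets. Adding $T$ gives $k+1$ classes. \hfill$\square$

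\end{document}
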